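\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\tmix}{t_{\textsc{mix}}}

\title{Cutoff for the Diaconis--Gangolli walk on magic squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Diaconis--Gangolli walk on $n\times n$ contingency tables whose rows and columns all sum to $r$, when $n\to\infty$ and $r/n\to\rho>0$. We show that the walk, with steps taken at Poisson times, has a total-variation cutoff after $\frac12n^3\log n$ steps, for every $\rho$. This exceeds by a factor of order $n$ the known mixing time of the same walk modulo a fixed integer. From a table with bounded entries, on the other hand, $n^2(\log n)^{O(1)}$ steps are enough. The proof is built on the solid-liquid picture that Merle and Salez developed for the zero-range process. The new feature is that large entries can only melt with the help of particles that have already left, so the liquid grows exponentially from a small seed. The tools are a pathwise bound on entropy production, a Feynman--Kac estimate, and a logarithmic Sobolev inequality obtained by cutting the entries into random cycles.
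\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model and results}

A \emph{contingency table} is a matrix of non-negative integers with prescribed row and column sums. The problem of sampling one uniformly comes from statistics \cite{DE}, and the standard Markov chain for it was described by Diaconis and Gangolli in 1995 \cite{DG}. At each step, two rows and two columns are drawn at random, and one of the two matrices
\[
\pm\begin{pmatrix}+1&-1\\-1&+1\end{pmatrix}
\]
is added at their intersection, unless this creates a negative entry. Its rate of convergence has mostly been studied when the number of rows is bounded, or after the positivity constraint has been removed. Here we keep the constraint and let both dimensions grow. We treat the case of equal margins, known as \emph{magic squares}:
\[
\Omega:=\Big\{x\in\dZ_+^{n\times n}\colon \text{every row and every column of $x$ sums to }r\Big\}.
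\]
We view $x_{ij}$ as a number of particles in the \emph{cell} $p=(i,j)$, and we call rows and columns \emph{lines}. A \emph{move} lowers by one two non-zero cells $(i,j),(i',j')$ with $i\ne i'$ and $j\ne j'$, and raises by one the cells $(i,j'),(i',j)$. Set $q(x,x')=n^{-2}$ if a move leads from $x$ to $x'$, and $q(x,x')=0$ otherwise. The walk $(X(t)\colon t\ge0)$ is the continuous-time chain with generator
\[
(\cL f)(x):=\sum_{x'\in\Omega}q(x,x')\left(f(x')-f(x)\right).
\]
Equivalently, Diaconis--Gangolli steps are attempted at rate $(n-1)^2/2$. The rates are symmetric and the moves connect $\Omega$ \cite{DG}, so $P_t=e^{t\cL}$ converges to the uniform law $\pi$. For $\varepsilon\in(0,1)$, the mixing time from $x$ and its worst-case version are
\[
\tmix(x;\varepsilon):=\min\left\{t\ge0\colon\|P_t(x,\cdot)-\pi\|_{\textsc{tv}}\le\varepsilon\right\},
\qquad
\tmix(\varepsilon):=\max_{x\in\Omega}\tmix(x;\varepsilon).
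\]
Throughout the paper, the average entry is of order one:
\begin{equation}\label{regime}
n\to\infty,\qquad \frac rn\to\rho\in(0,\infty).
\end{equation}

\begin{theorem}[Worst-case mixing time and cutoff]\label{th:main}
In the regime (\ref{regime}), for each fixed $\varepsilon\in(0,1)$,
\[
n\log n-O(n)\ \le\ \tmix(\varepsilon)\ \le\ n\log n+O\left(n(\log\log n)^2\right).
\]
\end{theorem}

The leading term involves neither $\varepsilon$ nor $\rho$. Thus there is a cutoff, located at $\frac12n^3\log n$ attempted steps. The lower bound comes from the diagonal table. Our second result shows how much is gained by a better starting point. Write $\|x\|_\infty$ for the largest entry of $x$.

\begin{theorem}[Mixing from a table with large support]\label{th:fast}
Fix $\sigma_0>0$ and $\varepsilon\in(0,1)$. There is a constant $C=C(\rho,\sigma_0)$ such that, in the regime (\ref{regime}) and for large $n$, every $x\in\Omega$ with at least $\sigma_0n^2$ non-zero entries satisfies
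\[
\tfrac12\|x\|_\infty-(\log n)^C\ \le\ \tmix(x;\varepsilon)\ \le\ C\|x\|_\infty+(\log n)^C.
\]
\end{theorem}

A table with bounded entries satisfies the assumption automatically. From such a table, the walk therefore mixes in $n^2(\log n)^{O(1)}$ steps, which is nearly linear in the number of cells. We do not treat unequal margins, and we do not determine the width of the cutoff window. The heuristic below leads us to conjecture that $\tmix(\varepsilon)=n\left(\log r+2\rho+\frac12\rho^2+o(1)\right)$.

\subsection{The autocatalytic heuristic}

Let $a_i$ and $b_j$ be the numbers of non-zero entries in row $i$ and in column $j$, and let $S\ge n$ be their number in the whole table. We normalize these as
\[
\alpha_i:=\frac{a_i}n,\qquad\beta_j:=\frac{b_j}n,\qquad\sigma:=\frac S{n^2},
\qquad\text{and we set}\qquad z:=\frac r{r+n}.
\]
Counting moves shows that the cell $(i,j)$ is raised and lowered at respective rates
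\begin{equation}\label{rates}
q^+_{ij}=\alpha_i\beta_j-d_{ij},\qquad q^-_{ij}=\sigma\one_{(x_{ij}>0)}-d_{ij},
\qquad d_{ij}:=\frac{a_i+b_j-1}{n^2}\one_{(x_{ij}>0)}\in\Big[0,\frac2n\Big].
\end{equation}
So a cell with many particles loses them no faster than a cell with only one. The unit-rate zero-range process has the same property, and we borrow the idea by which Merle and Salez \cite{MS} found its mixing time on the complete graph. They regard the large piles as a \emph{solid} and the other particles as a \emph{liquid}. The liquid equilibrates fast, and so mixing happens when the last pile has melted.

For tables, a particle can only leave a pile together with a partner from another non-zero cell. The melting rate is thus proportional to $\sigma$, and the liquid catalyzes its own production. Start from the diagonal table, for which $S=n$. Each of the $n$ piles emits particles at rate about $S/n^2$, and each of these enlarges the support. Hence $S\approx ne^{t/n}$, and the support needs time $n\log n$ to become macroscopic. The piles should then disappear within a further time $O(n)$.

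More precisely, a liquid of density $u$ should have geometric entries, so that $\sigma\approx u/(1+u)$ and $du/dt\approx\sigma(1-\sigma)/n$. Integrating from $u=1/n$ to $u=\rho$ gives the conjecture above. None of these approximations is used in the proofs.

\subsection{Proof outline}

From now on, $n$ is large. The letters $c,C$ denote positive constants that may change from line to line and depend only on $\rho$, and on $\sigma_0$ where it appears. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-k})$ for every $k$, uniformly over the initial states under consideration. The upper bounds rest on three propositions, one per section.

Section \ref{sec:growth} shows that no initial table delays the liquid much more than the diagonal one. A general table can have very uneven lines, and its support need not grow monotonically. We therefore follow the entropy produced along the trajectory rather than $S$ itself.

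\begin{proposition}[Growth]\label{pr:growth}
There is $\sigma_0=\sigma_0(\rho)>0$ such that, from any initial table, the time $\tau:=\inf\{t\colon\sigma(X(t))\ge\sigma_0\}$ is w.o.p.\ at most $n\log n+Cn(\log\log n)^2$.
\end{proposition}

Section \ref{sec:melting} shows that a macroscopic liquid melts all piles in linear time, and that they do not form again. Define the set of \emph{liquid tables} by
\[
\Omega_L:=\{x\in\Omega\colon\|x\|_\infty\le L\},\qquad L:=\lceil\log^3n\rceil.
\]

\begin{proposition}[Melting]\label{pr:melting}
Fix $\sigma_0>0$. If $X(0)=x$ and $\sigma(x)\ge\sigma_0$, then w.o.p.\ $X(t)\in\Omega_L$ for all $t\in[C\|x\|_\infty,n^2]$.
\end{proposition}

Applying these two results in succession to the stationary walk gives
\begin{equation}\label{piliquid}
\pi(\Omega\setminus\Omega_L)=O(n^{-k})\qquad\text{for every }k.
\end{equation}

Section \ref{sec:liquid} deals with the relaxation of a liquid table. In \cite{MS}, the relative entropy is first made small compared with the number of sites, and a spectral gap does the rest. With $n^2$ cells, this would at best give a time $o(n^2)$, so we need a quantitative form of the entropy step. Write $D(\nu\|\mu)=\sum\nu\log(\nu/\mu)$ for relative entropy, and
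\[
\cI(\nu):=\frac12\sum_{x,x'}q(x,x')\left(\sqrt{\nu(x')}-\sqrt{\nu(x)}\right)^2.
\]

\begin{proposition}[Log-Sobolev inequality for the liquid]\label{pr:lsi}
Every law $\nu$ supported on $\Omega_L$ satisfies
\[
D(\nu\|\pi)\le L^C\Big(\cI(\nu)+\frac1n\Big).
\]
\end{proposition}

We will use the shorthands $\Delta f:=f(x')-f(x)$ and $\langle F\rangle:=\sum_{x'}q(x,x')F(x,x')$, so that $\cL f=\langle\Delta f\rangle$. Note that a move changes each $a_i$ and $b_j$ by at most $1$ and $S$ by at most $2$. Moreover, the total jump rate is at most $n^2/2$, and $\log|\Omega|\le Cn^2$.

\subsection{Related works}

For tables of fixed dimensions, Diaconis and Saloff-Coste showed that the mixing time of the walk is quadratic in the total sum; see \cite{DSt}. Hernek \cite{Her} gave a polynomial bound for two rows, and Chung, Graham and Yau \cite{CGY} gave one for a modified walk with large margins. The $2\times2$ heat-bath variant mixes rapidly when the number of rows is bounded \cite{CDGJM}. On the algorithmic side, tables with large margins can be sampled through the transportation polytope \cite{DKM}, and a polynomial-time sampler for arbitrary margins has recently been announced \cite{OAI}.

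The closest sharp result is due to Nestoridi and Nguyen \cite{NN}; see also \cite{FH}. They proved cutoff when the entries are taken modulo an integer, which turns the chain into a random walk on an abelian group. For a fixed modulus, it occurs after order $n^2\log n$ steps. Theorem \ref{th:main} shows that positivity changes this order. Simper \cite{Sim} analyzed the chain induced on tables by random transpositions, whose equilibrium is not uniform. For binary tables, Tikhomirov and Youssef \cite{TY} obtained sharp functional inequalities in the sparse regular case by comparison with random transpositions. Fu, Qin and Wang \cite{FQW} proved a polynomial bound for all binary margins, and proposed the chain on integer tables as the next target. We know of no earlier result giving the order of the mixing time in the regime (\ref{regime}).

Besides the strategy of \cite{MS}, we use the following ideas from the literature. Lemma \ref{lm:second} is a variant of the fluctuation identities for entropy production \cite{LS,Sei}. Passing from a Dirichlet form bound to a time integral by the Feynman--Kac formula is standard in hydrodynamic limits \cite{KL}. The cycle decomposition of Section \ref{sec:cycles} is the one behind the Burnside process on tables, studied by Dittmer \cite{Dit} and by Diaconis and Howes \cite{DH}. Lemma \ref{lm:poisson} combines the Bochner method of \cite{BCDP,KKO} with entropic independence \cite{AJKPV} and localization by thinning \cite{CFYZ,CE}. We prove the forms that we need. The only non-classical result we quote is the log-Sobolev inequality (\ref{transpositions}) for random transpositions.

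\section{Growth of the liquid phase}\label{sec:growth}

Because the rates are symmetric, a trajectory that has produced entropy $J$ is unlikely to end in a set of fewer than $e^J$ tables. We will show that a table of description length $K$ produces entropy at rate at least about $K/n$. Together, these two facts force exponential growth.

\subsection{Entropy production}

Let $G$ be a function on $\Omega^2$ with values in $[0,n^3]$, and define
\[
\cP^+(x):=\langle\log(1+G(x,x'))\rangle,\qquad
\cP^-(x):=\langle G(x',x)\rangle,\qquad
\cP:=\Big(1-\frac4{\log n}\Big)\cP^+-\cP^-.
\]

\begin{lemma}[Pathwise second law]\label{lm:second}
If $K\colon\Omega\to\dR$ satisfies $\sum_xe^{-K(x)}\le1$, then w.o.p.
\[
\int_0^t\cP(X(s))\,ds\ \le\ K(X(t))+2\log^4n\qquad\text{for all }t\le n^2.
\]
\end{lemma}

\begin{proof}
Let $\psi:=\log(1+G)\in[0,4\log n]$. Let $\Sigma(t)$ be the sum of $\psi$ over the jumps made up to time $t$, and set $A(t):=\Sigma(t)-\int_0^t\cP^-(X(s))ds$. Conditioning on the first jump gives $\EE_x[e^{A(t)}\one_{(X(t)=y)}]=e^{tM}(x,y)$, where
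\[
M(x,y)=q(x,y)(1+G(x,y))\quad(y\ne x),\qquad M(x,x)=-\sum_{y}q(x,y)(1+G(y,x)).
\]
As $q$ is symmetric, the columns of $M$ sum to zero. The entries of $e^{tM}$ are therefore at most $1$, and $\EE[e^{A(t)-K(X(t))}]\le1$ for each $t$.

Consider the first time at which $A-K(X)$ exceeds $\log^4n$. With conditional probability at least $1/2$, no jump occurs in the next $n^{-5}$ units of time. During that period $A$ loses at most $1$, since $\cP^-\le n^5$. Integrating the previous bound over $[0,n^2+1]$ shows that the probability that this time is at most $n^2$ is $O(n^7e^{-\log^4n})$.

Finally, put $\lambda:=\log^{-2}n$. The process $\exp\{-\lambda\Sigma(t)+\int_0^t\langle1-e^{-\lambda\psi}\rangle(X(s))ds\}$ is a martingale, so w.o.p.\ it never exceeds $e^{\log^2n}$. Since $1-e^{-\lambda\psi}\ge(1-4/\log n)\lambda\psi$, we then have $\Sigma(t)\ge(1-4/\log n)\int_0^t\cP^+(X(s))ds-\log^4n$ for all $t$.
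\end{proof}

Write $\ell:=\log(1/\sigma)\in[0,\log n]$. Call a cell \emph{exposed} if $x_{ij}\ge2$ and $a_ib_j\le S/\log^2n$, and let $S^\star\le S$ be the number of exposed cells. Such cells lose particles much faster than they receive them. For a move $x\to x'$ that lowers $p$ and $p'$, we choose
\[
G(x,x'):=g_p(x)+g_{p'}(x),\qquad g_{ij}:=\frac1{a_ib_j}\Big(\frac{Sx_{ij}}r+n\one_{(x_{ij}\ge2)}\Big).
\]

\begin{lemma}[Production rate]\label{lm:production}
With this choice, $n\cP\ge\frac13S\ell-CS$ on all of $\Omega$. Moreover,
\[
n\cP\ge(S+S^\star)\ell-CS\qquad\text{whenever }S\ge n\log^2n.
\]
\end{lemma}

\begin{proof}
A move changes $a_i$, $b_j$ and $S$ by a factor of at most $2$. The reverse of a move lowers the two cells that were raised, and $q_{ij}^+\le a_ib_j/n^2$. Hence
\[
\cP^-\le\frac8{n^2}\sum_{i,j}\Big(\frac{S(x_{ij}+1)}r+n\one_{(x_{ij}\ge1)}\Big)\le\frac{CS}n.
\]
To bound $\cP^+$, set $h_{ij}:=\frac{x_{ij}}r\log(1+\frac S{a_ib_j})\le3\frac{x_{ij}}r\log n$. By concavity, $e^{h_{ij}}-1\le\frac{Sx_{ij}}{ra_ib_j}$. The line sums and Jensen's inequality give
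\[
\sum_{i,j}h_{ij}\ge n\log S-\sum_i\log a_i-\sum_j\log b_j\ge n\ell,
\qquad
\sum_{i,j}h_{ij}(a_i+b_j)\le6S\log n.
\]
A non-zero cell $(i,j)$ is lowered by $S-a_i-b_j+1$ moves, and $\log(1+g_p+g_{p'})\ge(h_p+h_{p'})/2$. Thus $n^2\cP^+\ge\frac12S(n\ell-6\log n)$, which proves the first claim.

For the second one we use
\begin{equation}\label{superadd}
\log(e^s+e^t-1)\ge s+t-st\qquad(s,t\ge0).
\end{equation}
This holds because both sides agree on the axes and the mixed derivative on the left is at least $-1$. Assume that $S\ge n\log^2n$, and let $h^\star:=n\ell/S\le1/\log n$. At an exposed cell, $e^{h^\star}-1\le2h^\star\le n/(a_ib_j)$. So (\ref{superadd}) shows that, for every cell,
\[
\bar h_p:=\Big(1-\frac1{\log n}\Big)h_p+h^\star\one_{(p\text{ exposed})}\ \le\ \log(1+g_p).
\]
The sum $H:=\sum_p\bar h_p$ lies between $(1-1/\log n)\,n\ell\,(1+S^\star/S)$ and $4n\log n$. Applying (\ref{superadd}) to $\bar h_p,\bar h_{p'}$ and summing over moves, we get
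\[
n^2\cP^+\ \ge\ H(S-2n)-\frac{H^2}2\ \ge\ \Big(1-\frac3{\log n}\Big)SH.
\]
Since $\ell\le\log n$, the factors $1-O(1/\log n)$ are absorbed by the term $CS$.
\end{proof}

\subsection{Description length and exponential growth}

\begin{lemma}[Counting]\label{lm:counting}
For $C$ large enough, each of the functions
\[
K_1:=2S\ell+CS,\qquad K_2:=(S+S^\star)\ell+CS\log\log n
\]
satisfies $\sum_xe^{-K(x)}\le1$.
\end{lemma}

\begin{proof}
We repeatedly use $\binom mk\le m^k/k!\le(m/S)^ke^S$. There are $\binom{rn}k$ sequences of $k$ positive integers with sum at most $rn$. So the number of tables with a given $S$ is at most $\binom{n^2}S\binom{rn}S\le e^{2S\ell+CS}$.

Now fix also $S^\star$ and the number $S_1$ of entries equal to $1$. The vectors $(a_i)$ and $(b_j)$ are compositions of $S$, and can be chosen in at most $4^S$ ways. The positions of the ones and of the exposed cells can be chosen in at most $e^{(S_1+S^\star)\ell+2S}$ ways. The other non-zero cells satisfy $a_ib_j>S/\log^2n$. As $\sum a_ib_j=S^2$, at most $S\log^2n$ cells have this property, which leaves at most $(e\log^2n)^S$ choices. The values of the entries larger than $1$ can be chosen in at most $e^{(S-S_1)\ell+CS}$ ways. The product of these bounds is at most $e^{(S+S^\star)\ell+CS\log\log n}$.

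The triple $(S,S^\star,S_1)$ takes polynomially many values and $S\ge n$, so the sum over it only affects $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:growth}]
Let $J(t):=\int_0^t\cP(X(s))ds$, and work on the event that Lemma \ref{lm:second} holds for both $K_1$ and $K_2$. Take $\sigma_0$ small, so that $\ell$ exceeds a large constant before time $\tau$. For $t<\tau\wedge n^2$, the right derivative of $J$ then satisfies
\[
nJ'\ge\tfrac14S\ell\ge S\ge n,\qquad\text{while}\qquad J\le3S\ell\le2n^2.
\]
We may assume that $\tau>n$. On $[n,\tau\wedge n^2)$, the function $\Lambda:=\log(n^2/J)$ therefore takes values in $[-1,\log n]$ and satisfies $-n\Lambda'\ge1/12$.

Suppose that $0<\Lambda\le\log n-4\log\log n$. Then $J\ge n\log^4n$, which forces $S\ge n\log^2n$. The second bound of Lemma \ref{lm:production} and the bound by $K_2$ give
\[
-n\Lambda'=\frac{nJ'}J\ \ge\ \frac{\ell-C}{\ell+C\log\log n}\ \ge\ 1-\frac{C_1\log\log n}\ell
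\]
for some constant $C_1\ge1$. If $S\le J$, then $\ell\ge\Lambda$. If $S>J$, then $nJ'\ge S$ gives $-n\Lambda'\ge1$. In both cases, $-n\Lambda'\ge1-C_1(\log\log n)/\Lambda$. Hence the time that $\Lambda$ spends in $[2C_1\log\log n,\ \log n-4\log\log n]$ is at most
\[
n\int_1^{\log n}\Big(1+\frac{2C_1\log\log n}u\Big)du\ \le\ n\log n+2C_1n(\log\log n)^2.
\]
The rest of $[-1,\log n]$ has length $O(\log\log n)$ and is crossed at speed at least $1/(12n)$. This bounds $\tau\wedge n^2$, and hence $\tau$, as claimed.
\end{proof}

\subsection{Persistence of the liquid}

\begin{lemma}[No return]\label{lm:return}
For each $\sigma_0>0$ there is $\sigma_1>0$ such that, if $\sigma(X(0))\ge\sigma_0$, then w.o.p.\ $\sigma(X(t))\ge\sigma_1$ for all $t\le n^2$.
\end{lemma}

\begin{proof}
Let $t_0:=\sigma_0^2/128$, and let $E$ be the event that at most $t_0n^2$ jumps occur in $[0,t_0]$. It holds w.o.p. Fix $y\in\Omega$ and put $d(x):=\sum_p|x_p-y_p|$. On $E\cap\{X(t_0)=y\}$, we have $d\le4t_0n^2$ and $\sigma\ge\sigma_0-2t_0$ throughout $[0,t_0]$. The total jump rate is then at least $S(S-2n)/(2n^2)\ge\sigma_0^2n^2/4$. The moves that touch a cell where $x$ and $y$ differ have total rate at most $2d$, and every other move increases $d$ by $4$. Thus
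\[
\cL d\ \ge\ \sigma_0^2n^2-16d\ \ge\ \sigma_0^2n^2/2,
\]
and the martingale $d(X(t))-d(X(0))-\int_0^t\cL d(X(s))ds$ is at most $-\sigma_0^2t_0n^2/2$ at time $t_0$. Its jumps have size at most $4$ and rate at most $n^2$. The exponential martingale inequality yields
\[
\PP(E,\,X(t)=y)\le e^{-cn^2}\qquad\text{for all }y\in\Omega
\]
at $t=t_0$. This extends to all $t\ge t_0$, because $P_{t-t_0}$ is doubly stochastic.

By Lemma \ref{lm:counting}, at most $e^{cn^2/2}$ tables have $\sigma<2\sigma_1$ if $\sigma_1$ is small enough. So w.o.p.\ $\sigma\ge2\sigma_1$ at all times $t_0+k/n$ with $0\le k\le n^3$. Moreover, w.o.p.\ at most $n$ jumps occur between any two consecutive such times. On $[0,t_0]$, the claim follows from $E$.
\end{proof}

\section{Melting of the solid phase}\label{sec:melting}

At equilibrium, the $\alpha_i$ and $\beta_j$ are expected to be near $z$, and by (\ref{rates}) a pile then has drift near $z^2-z<0$. We measure the distance from this situation by
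\[
Z:=n\sum_i(\alpha_i-z)^6+n\sum_j(\beta_j-z)^6.
\]
We first show that the largest entry tends to decrease when $Z/n^2$ is small. We then show that $Z/n^2$ cannot be large for long.

\subsection{A smoothed maximum}

Even when $Z/n^2$ is small, the two lines through a given pile may be atypical. We compensate for this by adding a bounded correction to each entry.

\begin{lemma}[Downward drift]\label{lm:drift}
There is a function $V\colon\Omega\to\dR$ such that
\begin{enumerate}[(i)]
\item $\left|V(x)-\|x\|_\infty-\log^2n\right|\le C\log n$;
\item $|\Delta V|\le2$ for every move, and $\langle|\Delta V|\rangle\le C$;
\item $\cL V\le-c+CZ/n^2$ whenever $V\ge2\log^2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\bar\rho:=r/n$, so that $(1-z)\bar\rho=z$, and let $k$ be a large fixed integer. Set
\[
F_i:=\frac1n\sum_j\sum_{l=1}^{x_{ij}}(l\wedge k)\ \in[0,k\bar\rho],
\]
and define $F'_j$ in the same way for columns. Then
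\[
\cL F_i=\frac1n\sum_j\left[q^+_{ij}\big((x_{ij}+1)\wedge k\big)-q^-_{ij}(x_{ij}\wedge k)\right].
\]
Since $|\sigma-z|\le\frac1n\sum_j|\beta_j-z|\le(Z/n^2)^{1/6}$, we may replace $q^+_{ij}$ by $z\alpha_i$ and $q^-_{ij}$ by $z$ at the price of an error $O(\mathfrak e)$, where $\mathfrak e:=(Z/n^2)^{1/6}+1/n$. Moreover, $(l+1)\wedge k\ge1+(1-1/k)(l\wedge k)$ for $l\in\dZ_+$, and $\frac1n\sum_j(x_{ij}\wedge k)\le\bar\rho\wedge k\alpha_i$. It follows that
\[
\cL F_i\ge z\,\Xi(\alpha_i)-C\mathfrak e,\qquad
\Xi(\alpha):=\alpha-(\bar\rho\wedge k\alpha)\Big(1-\alpha+\frac\alpha k\Big).
\]
Let $\kappa:=(1-z)\big(1+(\bar\rho+\frac12)/k\big)$, and consider the function $\alpha\mapsto\kappa\,\Xi(\alpha)-\alpha^2+z$. It decreases on $[0,\bar\rho/k]$, where $\Xi(\alpha)=-(k-1)\alpha(1-\alpha)$, and it is concave on $[\bar\rho/k,1]$. Its values at $\bar\rho/k$ and at $1$ are $\frac z{2k}+O(k^{-2})$ and $\frac{1-z}{2k}+O(k^{-2})$. We can thus fix $k$ so that this function is at least $c$ on $[0,1]$.

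Define the corrected entries $\tilde x_{ij}:=x_{ij}-\frac\kappa{2z}(F_i+F'_j)$. By (\ref{rates}), $\cL x_{ij}=\alpha_i\beta_j-\sigma\one_{(x_{ij}>0)}$. Using $2\alpha_i\beta_j\le\alpha_i^2+\beta_j^2$, we obtain
\[
\cL\tilde x_p\le-c+C\mathfrak e+\one_{(x_p=0)}.
\]
We also have $|\tilde x_p-x_p|\le C$, $|\Delta\tilde x_p|\le2$ and $\langle|\Delta\tilde x_p|\rangle\le C$. For a small constant $\theta\in(0,1/2)$, set
\[
V:=\log^2n+\frac1\theta\log\sum_pe^{\theta\tilde x_p},\qquad
\omega_p:=\frac{e^{\theta\tilde x_p}}{\sum_{p'}e^{\theta\tilde x_{p'}}}.
\]
Property (i) is clear. From $\Delta V=\theta^{-1}\log\sum_p\omega_pe^{\theta\Delta\tilde x_p}$, we get $|\Delta V|\le2$ and
\[
\sum_p\omega_p\Delta\tilde x_p\ \le\ \Delta V\ \le\ \sum_p\omega_p\left(\Delta\tilde x_p+\theta(\Delta\tilde x_p)^2\right),
\]
which gives (ii). If $V\ge2\log^2n$, then $\|x\|_\infty\ge\frac12\log^2n$, and the empty cells have total weight $o(1)$ under $\omega$. Hence $\cL V\le-c+C\mathfrak e+C\theta+o(1)$, with $c$ and $C$ independent of $\theta$. Choosing $\theta$ small and applying Young's inequality to $\mathfrak e$ proves (iii).
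\end{proof}

\subsection{The cost of unbalanced lines}

The next estimate will be used again in Section \ref{sec:liquid}. The exponent $6$ in $Z$ was chosen to make its error term small.

\begin{lemma}[Balance]\label{lm:balance}
There are $c,C$ such that every law $\nu$ on $\Omega$ satisfies $\EE_\nu[\Theta]\le\cI(\nu)$, where
\[
\Theta:=\frac1V\Big(c\,\sigma^6Z-\frac C{n\sigma^{20}}\Big).
\]
\end{lemma}

\begin{proof}
If $\psi(x,x')=-\psi(x',x)$, then $\nu(x)e^{-\psi(x,x')}+\nu(x')e^{-\psi(x',x)}\ge2\sqrt{\nu(x)\nu(x')}$, and therefore $\EE_\nu\langle1-e^{-\psi}\rangle\le\cI(\nu)$. It is thus enough to find an antisymmetric $\psi$ with $\langle1-e^{-\psi}\rangle\ge\Theta$. Put
\[
y_i:=\frac{\alpha_i-\sqrt{z\sigma}}{\alpha_i+\sqrt{z\sigma}},\qquad
y'_j:=\frac{\beta_j-\sqrt{z\sigma}}{\beta_j+\sqrt{z\sigma}},\qquad
\lambda_{ij}:=y_i^5+(y'_j)^5,\qquad w_{ij}:=\binom{x_{ij}+1}2.
\]
Then
\[
y_i+y'_j=\frac{2(\alpha_i\beta_j-z\sigma)}{(\alpha_i+\sqrt{z\sigma})(\beta_j+\sqrt{z\sigma})},
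\]
and the denominator lies between $\alpha_i\beta_j+z\sigma$ and $4$. The number $\lambda_{ij}$ has the sign of $y_i+y'_j$, and $\frac1{16}|y_i+y'_j|^5\le|\lambda_{ij}|\le5|y_i+y'_j|$. Consequently, $Q:=\sum_{i,j}\lambda_{ij}(\alpha_i\beta_j-z\sigma)(x_{ij}+1)$ satisfies
\begin{equation}\label{signal}
Q\ge c\sum_{i,j}\lambda_{ij}^2(\alpha_i\beta_j+\sigma)(x_{ij}+1),
\qquad
Q\ge c\sum_{i,j}(\alpha_i\beta_j-z\sigma)^6\ge c\,\sigma^6Z.
\end{equation}
The last step is Jensen's inequality along each line, since the $\alpha_i$ and the $\beta_j$ both average to $\sigma$.

For a constant $\theta\in(0,1/16)$, let $\psi:=\psi_0+\psi_1$, where
\[
\psi_0:=\frac\theta V\sum_p\lambda_p\,\Delta w_p,\qquad
\psi_1:=\frac\theta2\sum_p\Delta\Big(\frac{\lambda_p}V\Big)\Delta w_p.
\]
This function is antisymmetric. A move affects four cells, and $|\Delta w_p|\le x_p+1\le V(x)\wedge V(x')$. So $|\psi_0|,|\psi_1|\le1/2$, and
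\[
1-e^{-\psi}\ \ge\ \psi-\psi^2\ \ge\ \psi_0-2\psi_0^2-2|\psi_1|.
\]
We bound the three terms using $Q$ and $M:=\sum_iy_i^4+\sum_j(y'_j)^4$. By (\ref{rates}),
\[
\cL w_{ij}=(\alpha_i\beta_j-z\sigma)(x_{ij}+1)+\sigma\big(z-(1-z)x_{ij}\big)-d_{ij}.
\]
The middle term sums to zero along every line, so it vanishes when summed against $\lambda_{ij}$. Hence $\langle\psi_0\rangle\ge\theta(Q-2M)/V$. By Cauchy--Schwarz and (\ref{signal}), $\langle\psi_0^2\rangle\le C\theta^2Q/V$.

Next, $y_i=(a_i-\sqrt{zS})/(a_i+\sqrt{zS})$ has partial derivatives $O(S^{-1/2})$ in $a_i$ and $S$. Therefore $|\Delta\lambda_{ij}|\le CS^{-1/2}\big(y_i^4+(y_j')^4+S^{-2}\big)$. Since $|\lambda_p|\le M$, each of the four affected cells satisfies
\[
\Big|\Delta\Big(\frac{\lambda_p}V\Big)\Delta w_p\Big|\le\frac{2|\Delta\lambda_p|(x_p+1)+M|\Delta V|}V.
\]
Each cell changes at rate at most $2$, and $x_p+1$ sums to $r+n$ along each line. Using Lemma \ref{lm:drift}(ii) and $S\ge n$, we find $\langle|\psi_1|\rangle\le C\theta\sigma^{-1/2}(M+1/n)/V$. For $\theta$ small enough, we have shown that
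\[
V\langle1-e^{-\psi}\rangle\ \ge\ c\,\sigma^6Z-C\sigma^{-1/2}\Big(M+\frac1n\Big).
\]
Finally, $|y_i|\le C\sigma^{-1/2}(|\alpha_i-z|+|\sigma-z|)$, and likewise for $y_j'$. So $\sum y_i^6+\sum(y'_j)^6\le C\sigma^{-3}Z/n$, and H\"older's inequality gives
\[
\sigma^{-1/2}M\le C(\sigma^6Z)^{2/3}\big(n^{-1}\sigma^{-39/2}\big)^{1/3}.
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Proof of melting}

\begin{proof}[Proof of Proposition \ref{pr:melting}]
We write $V(t)$ for $V(X(t))$, and similarly for other functions. The symmetric matrix $\cL+\Theta$ has a non-negative top eigenvector, so Lemma \ref{lm:balance} says that its eigenvalues are non-positive. By the Feynman--Kac formula, $\EE_x[\exp\int_0^{n^2}\Theta(t)dt]\le|\Omega|^{1/2}\le e^{Cn^2}$. With Markov's inequality and Lemma \ref{lm:return}, this shows that w.o.p.
\begin{equation}\label{budget}
\int_0^{n^2}\frac{Z(t)}{n^2V(t)}\,dt\le C.
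\end{equation}
Let $m:=\theta\log^2n$, with $\theta$ a small constant. Since $V\ge\frac12\log^2n$, Lemma \ref{lm:drift}(ii) gives
\[
\frac{\cL(V^m)}{V^m}\le\left\langle e^{m\Delta V/V}-1\right\rangle\le\frac mV\left(\cL V+C\theta\right).
\]
Apply the maximal inequality to the corresponding supermartingale, started at a stopping time $s$. With probability at least $1-e^{-m}$,
\[
\log\frac{V(t)}{V(s)}\le1+\int_s^t\frac{\cL V(u)+C\theta}{V(u)}\,du\qquad\text{for all }t\ge s.
\]
We use this for $s=0$ and for the first $n^4$ jump times, which w.o.p.\ include all jump times in $[0,n^2]$. Take $\theta$ small, and insert Lemma \ref{lm:drift}(iii) and (\ref{budget}). We obtain constants $c_2,C_2$ such that w.o.p.
\begin{equation}\label{logV}
\log\frac{V(t)}{V(s)}\le C_2-c_2\int_s^t\frac{du}{V(u)}
\end{equation}
whenever $s\le t\le n^2$, $s$ is $0$ or a jump time, and $V\ge2\log^2n$ on $[s,t)$.

On such an interval, (\ref{logV}) first gives $V\le e^{C_2}V(s)$. Substituting this back into the integral shows that, within time $CV(s)$, the function $V$ is halved or falls below $2\log^2n$. If $V(0)\ge2\log^2n$, then $V(0)\le3\|x\|_\infty$. Summing a geometric series, we see that in all cases $V$ has been below $2\log^2n$ by time $C\|x\|_\infty$.

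Every later excursion above this level begins at a jump time, from a value at most $2\log^2n+2$. By (\ref{logV}), it stays below $C\log^2n$ up to time $n^2$. Thus $\|X(t)\|_\infty\le V(t)\le L$ on the required interval.
\end{proof}

\section{Relaxation of a liquid table}\label{sec:liquid}

The difficulty in Proposition \ref{pr:lsi} comes from the exact line constraints. We will split a table into two parts. One part is a uniform matching, and it absorbs the constraints. The other has an explicit law, close to a convex perturbation of a product of Poisson laws. We begin with an inequality for such perturbations.

\subsection{Perturbed Poisson laws}

Let $\cC$ be a set of size at most $n^2L$, and let $w_\gamma\in[e^{-CL},1]$ for $\gamma\in\cC$. On $\dZ_+^\cC$, write $\be_\gamma$ for the unit vectors, $|\eta|=\sum_\gamma\eta_\gamma$ and $\nabla_\gamma g(\eta)=g(\eta+\be_\gamma)-g(\eta)$. Let $U\colon\dZ_+^\cC\to\dR$ satisfy, at every point and for all $\xi\in\dR^\cC$,
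\begin{equation}\label{convex}
|\nabla_\gamma U|\le\frac1L,\qquad
\sum_{\gamma,\gamma'}\left(1-e^{-\nabla_\gamma\nabla_{\gamma'}U}\right)\xi_\gamma\xi_{\gamma'}\ge-\frac1L\sum_\gamma\xi_\gamma^2.
\end{equation}
The law with \emph{potential} $U$ and \emph{intensities} $w$, and its \emph{birth rates}, are
\begin{equation}\label{gibbs}
\mu(\eta)\propto e^{-U(\eta)}\prod_\gamma\frac{w_\gamma^{\eta_\gamma}}{\eta_\gamma!},
\qquad B_\gamma:=w_\gamma e^{-\nabla_\gamma U}.
\end{equation}

\begin{lemma}[Log-Sobolev inequality under near-convexity]\label{lm:poisson}
Every law $\nu$ supported on $\{0,\ldots,L\}^\cC$ satisfies $D(\nu\|\mu)\le CL\,\cJ(\nu)$, where
\[
\cJ(\nu):=\sum_{\eta,\gamma}\Big(\sqrt{\nu(\eta)B_\gamma(\eta)}-\sqrt{\nu(\eta+\be_\gamma)(\eta_\gamma+1)}\Big)^2.
\]
\end{lemma}

\begin{proof}
For any positive intensities, (\ref{gibbs}) implies
\begin{equation}\label{ibp}
\EE_\mu[\eta_\gamma g(\eta)]=\EE_\mu[B_\gamma(\eta)g(\eta+\be_\gamma)],
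\qquad\text{so that}\qquad
m_\gamma:=\EE_\mu[\eta_\gamma]=w_\gamma(1+O(1/L)).
\end{equation}

\emph{Step 1: variance.} In this step, the intensities are arbitrary in $(0,2]$. Let $\cG$ be the generator under which $\eta_\gamma$ increases at rate $B_\gamma$ and decreases at rate $\eta_\gamma$. It is reversible for $\mu$, with Dirichlet form $\mathcal E(g)=\sum_\gamma\EE_\mu[B_\gamma(\nabla_\gamma g)^2]$. Expanding $\EE_\mu[(\cG g)^2]=-\sum_\gamma\EE_\mu[B_\gamma\nabla_\gamma g\,\nabla_\gamma\cG g]$ and using (\ref{ibp}) gives the Bochner identity of \cite{BCDP}:
\[
\EE_\mu[(\cG g)^2]=\mathcal E(g)+\sum_{\gamma,\gamma'}\EE_\mu\Big[B_\gamma\,B_{\gamma'}(\cdot+\be_\gamma)\,(\nabla_\gamma\nabla_{\gamma'}g)^2-B_\gamma\,(\nabla_\gamma B_{\gamma'})\,\nabla_\gamma g\,\nabla_{\gamma'}g\Big].
\]
Here $-\nabla_\gamma B_{\gamma'}=B_{\gamma'}(1-e^{-\nabla_\gamma\nabla_{\gamma'}U})$ and $B_\gamma\le3$. By (\ref{convex}), the right-hand side is at least $(1-3/L)\mathcal E(g)$.

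The same holds for the finite chain in which births are forbidden when $|\eta|\ge k$, with $\mu$ conditioned on $|\eta|\le k$. Indeed, the last term then sums to a square when $|\eta|=k-1$, and vanishes when $|\eta|=k$. Taking for $g$ an eigenfunction, we see that this chain has spectral gap at least $1-3/L$. Letting $k\to\infty$ yields
\begin{equation}\label{variance}
\mathrm{Var}_\mu(\phi\cdot\eta)\le(1+C/L)\sum_\gamma w_\gamma\phi_\gamma^2\qquad(\phi\in\dR^\cC).
\end{equation}

\emph{Step 2: entropy controls the means.} In this step, the intensities are arbitrary in $(0,1]$. Put $\Psi(u):=u\log u-u+1$ and $\epsilon:=L^{-1/2}$. We claim that every finitely supported $\nu$, with means $\hat m_\gamma:=\EE_\nu[\eta_\gamma]$, satisfies
\begin{equation}\label{means}
(1-C\epsilon)\sum_\gamma m_\gamma\Psi\Big(\frac{\hat m_\gamma}{m_\gamma}\Big)\le D(\nu\|\mu).
\end{equation}
Let $\Lambda(\phi):=\log\EE_\mu[e^{\phi\cdot\eta}]$. Tilting $\mu$ by $e^{\phi\cdot\eta}$ multiplies $w_\gamma$ by $e^{\phi_\gamma}$. Split $\phi=\phi'+\phi''$, where $\phi'$ retains the coordinates with $|\phi_\gamma|\le\epsilon$. Taylor's formula and (\ref{variance}) give
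\[
\Lambda(\phi')\le\sum_\gamma m_\gamma\Big(\phi'_\gamma+\frac{1+C\epsilon}2(\phi'_\gamma)^2\Big).
\]
Differentiating $t\mapsto\Lambda(\phi'+t\phi'')$ and using (\ref{ibp}) gives
\[
\Lambda(\phi)-\Lambda(\phi')\le\sum_\gamma m_\gamma\Big(e^{\phi''_\gamma}-1+C\epsilon^2\,|e^{\phi''_\gamma}-1|\Big).
\]
Now $\Psi(e^t)\ge ct^2$ for $|t|\le\epsilon$, and $\Psi(e^t)\ge c\,\epsilon|e^t-1|$ for $|t|>\epsilon$. Adding the two bounds, we get
\[
\Lambda(\phi)\le\sum_\gamma m_\gamma\left(e^{\phi_\gamma}-1+C\epsilon\Psi(e^{\phi_\gamma})\right).
\]
Insert this in the variational bound $D(\nu\|\mu)\ge\phi\cdot\hat m-\Lambda(\phi)$, and let $e^{\phi_\gamma}\to\hat m_\gamma/m_\gamma$. This proves (\ref{means}).

\emph{Step 3: thinning.} We return to the assumptions of the lemma. Hide each unit of $\eta$ independently with probability $\theta\in(0,1)$, and let $\zeta$ be the visible part. Denote this kernel by $T_\theta(\eta,\zeta)$, and set $\nu_\theta:=\nu T_\theta$ and $\mu_\theta:=\mu T_\theta$. Let $\nu^\zeta,\mu^\zeta$ be the conditional laws of the hidden part given $\zeta$, and let $\hat m_\gamma(\zeta),m_\gamma(\zeta)$ now denote their means. The law $\mu^\zeta$ has potential $U(\zeta+\cdot)$ and intensities $\theta w$, so Step 2 applies to it. By the chain rule,
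\[
\varphi(\theta):=\EE_{\nu_\theta}\big[D(\nu^\zeta\|\mu^\zeta)\big]=D(\nu\|\mu)-D(\nu_\theta\|\mu_\theta),
\]
with $\varphi(0+)=0$ and $\varphi(1-)=D(\nu\|\mu)$. The binomial formula for $T_\theta$ gives
\[
\partial_\theta\log\nu_\theta(\zeta)=\frac1\theta\sum_\gamma\hat m_\gamma(\zeta)-\frac{|\zeta|}{1-\theta},
\qquad
\frac{(\zeta_\gamma+1)\,\nu_\theta(\zeta+\be_\gamma)}{1-\theta}=\frac{\hat m_\gamma(\zeta)\,\nu_\theta(\zeta)}\theta,
\]
and the same identities hold for $\mu_\theta$ and $m_\gamma$. Differentiating the finite sum $D(\nu_\theta\|\mu_\theta)$, we deduce that
\begin{equation}\label{derivative}
\theta\varphi'(\theta)=\EE_{\nu_\theta}\sum_\gamma m_\gamma\Psi\Big(\frac{\hat m_\gamma}{m_\gamma}\Big).
\end{equation}
Thus $\varphi$ is non-decreasing, and (\ref{means}) reads $(1-C\epsilon)\theta\varphi'\le\varphi$. As $\epsilon\log n\to0$, integration over $[n^{-3},1]$ yields
\begin{equation}\label{top}
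D(\nu\|\mu)\le2n^3\varphi(n^{-3}).
\end{equation}

For smaller $\theta$, a cruder argument is enough. Let $\tilde m_\gamma(\zeta):=\theta\,\EE_\nu[B_\gamma(\eta)\,|\,\zeta]$. By (\ref{ibp}), the same expression under $\mu$ equals $m_\gamma(\zeta)$. Pinsker's inequality therefore gives
\[
\big(\sqrt{\tilde m_\gamma}-\sqrt{m_\gamma}\big)^2\le\frac{(\tilde m_\gamma-m_\gamma)^2}{m_\gamma}\le C\theta\,D(\nu^\zeta\|\mu^\zeta).
\]
On the other hand,
\begin{align*}
\nu_\theta(\zeta)\,\tilde m_\gamma(\zeta)&=\theta\sum_\eta\nu(\eta)B_\gamma(\eta)\,T_\theta(\eta,\zeta),\\
\nu_\theta(\zeta)\,\hat m_\gamma(\zeta)&=\theta\sum_\eta\nu(\eta+\be_\gamma)(\eta_\gamma+1)\,T_\theta(\eta,\zeta).
\end{align*}
By Cauchy--Schwarz, $\EE_{\nu_\theta}\sum_\gamma(\sqrt{\hat m_\gamma}-\sqrt{\tilde m_\gamma})^2\le\theta\cJ(\nu)$. Finally, $\Psi(u)\le C(1+\log_+u)(\sqrt u-1)^2$, and $\hat m_\gamma/m_\gamma\le e^{CL}/\theta$. Inserting these bounds in (\ref{derivative}), we obtain
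\[
\varphi'(\theta)\le C\Big(L+\log\frac1\theta\Big)\left(\cJ(\nu)+n^2L\,\varphi(\theta)\right).
\]
Integrate over $(0,n^{-3}]$ and absorb the last term in the left-hand side. This gives $\varphi(n^{-3})\le CLn^{-3}\cJ(\nu)$, and (\ref{top}) concludes the proof.
\end{proof}

\subsection{Cycle decomposition}\label{sec:cycles}

Given a matrix $x$ of non-negative integers, draw independently in each cell $p$ a uniform permutation of its $x_p$ particles. Let $Y_p$ be the number of fixed points, and $\eta_{p,s}$ the number of cycles of length $s\ge2$. Then $x=Y+\bar\eta$, where $\bar\eta_p:=\sum_ss\,\eta_{p,s}$. By Cauchy's formula, each such decomposition of $x$ has probability
\[
W(Y,\eta):=\prod_p\frac1{Y_p!}\prod_{p,s}\frac{s^{-\eta_{p,s}}}{\eta_{p,s}!}.
\]
If $x_p\ge1$, then $Y_p$ has mean $1$ and is non-zero with probability at least $1/2$. Its moments are at most those of a Poisson variable of mean $1$.

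For $x\in\Omega$, the line sums and the total sum of $Y$ are affine functions of $\eta$:
\[
u_i:=r-\sum_j\bar\eta_{ij},\qquad v_j:=r-\sum_i\bar\eta_{ij},\qquad N:=\sum_iu_i=\sum_jv_j.
\]
Call $\eta$ \emph{feasible} if all the $u_i$ and $v_j$ are non-negative. When $x$ has law $\nu$, we denote the law of $\eta$ by $\nu^\circ$.

Under $\pi$, the pair $(Y,\eta)$ has law $W/|\Omega|$. Given $\eta$, the matrix $Y$ therefore has the \emph{Fisher--Yates law}: give $u_i$ tokens to row $i$ and $v_j$ tokens to column $j$, match the $N$ row tokens uniformly to the $N$ column tokens, and count the pairs in each cell. Summing over $Y$, we find that for feasible $\eta$,
\begin{equation}\label{picirc}
\pi^\circ(\eta)=\frac1{|\Omega|}\cdot\frac{N!}{\prod_iu_i!\prod_jv_j!}\prod_{p,s}\frac{s^{-\eta_{p,s}}}{\eta_{p,s}!}.
\end{equation}
Until the end of Section \ref{sec:compare}, $\nu$ is a law supported on $\Omega_L$, and $f:=\nu/\pi$. The analogue of $Z$ is
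\[
Z^\circ(\eta):=n\sum_i\Big(\frac{u_i}n-z\Big)^6+n\sum_j\Big(\frac{v_j}n-z\Big)^6.
\]

\begin{lemma}[Removing the fixed points]\label{lm:fixed}
We have
\[
D(\nu\|\pi)\le D(\nu^\circ\|\pi^\circ)+L^2\,\cI(\nu)
\qquad\text{and}\qquad
\EE_{\nu^\circ}[Z^\circ]\le L^C\Big(\cI(\nu)+\frac1n\Big).
\]
\end{lemma}

\begin{proof}
Write $\mathrm{Ent}(g)=\EE[g\log g]-\EE[g]\log\EE[g]$. The log-Sobolev inequality for random transpositions \cite{DSC,LY} states that, for $N\ge2$ and $g\ge0$ on the symmetric group $\mathfrak S_N$ with its uniform law,
\begin{equation}\label{transpositions}
\mathrm{Ent}(g)\le\frac{C\log N}N\sum_{\text{transpositions }\mathfrak t}\EE\Big[\big(\sqrt{g(\cdot\,\mathfrak t)}-\sqrt g\big)^2\Big].
\end{equation}
By the chain rule, $D(\nu\|\pi)-D(\nu^\circ\|\pi^\circ)=\EE_\pi[\mathrm{Ent}(f\,|\,\eta)]$. We apply (\ref{transpositions}) to the matching of tokens. A transposition either leaves the table unchanged or performs a move, and the move that lowers $p,p'$ is performed by $Y_pY_{p'}$ transpositions. Hence
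\[
\EE_\pi[\mathrm{Ent}(f\,|\,\eta)]\le C\log n\ \EE_\pi\sum_{\text{moves}}\EE\Big[\frac{Y_pY_{p'}}{N\vee1}\,\Big|\,x\Big]\big(\Delta\sqrt f\big)^2.
\]
Given $x$, the sum of $Y$ over the other cells is independent of $Y_p,Y_{p'}$ and dominates a Binomial$(S-2,\frac12)$ variable. The conditional expectation is thus at most $2/(S-1)$. If $\Delta\sqrt f\ne0$, then $\|x\|_\infty\le L+1$, and so $S\ge rn/(L+1)$. Since
\begin{equation}\label{moves}
\EE_\pi\sum_{\text{moves}}\big(\Delta\sqrt f\big)^2=2n^2\,\cI(\nu),
\end{equation}
the first claim follows.

On $\Omega_L$ we have $\sigma\ge c/L$ and $1\le V\le2L$, so Lemma \ref{lm:balance} gives $\EE_\nu[Z]\le L^C(\cI(\nu)+1/n)$. Given $x$, the sum $u_i=\sum_jY_{ij}$ has mean $a_i$ and sixth central moment $O(n^3)$, and likewise for columns. Therefore $\EE[Z^\circ\,|\,x]\le C(Z+1/n)$, which proves the second claim.
\end{proof}

\subsection{A nearly convex potential}

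From now on, $\cC:=\{1,\ldots,n\}^2\times\{2,\ldots,L\}$ and $w_{p,s}:=z^s/s$. The law $\nu^\circ$ is supported on $\{0,\ldots,L\}^\cC$. For $m\in\{zn,zn^2\}$, define the remainder $R_m$ by
\[
\log\frac{\Gamma(t+1)}{\Gamma(m+1)}=(t-m)\log m+\frac{(t-m)^2}{2m}+R_m(t).
\]
We have $\sum_i(u_i-zn)^2-(N-zn^2)^2/n=\sum_i(u_i-N/n)^2$. So, on feasible $\eta\in\dZ_+^\cC$, the law (\ref{picirc}) is proportional to $e^{-U^\circ}\prod_\gamma w_\gamma^{\eta_\gamma}/\eta_\gamma!$, with
\begin{equation}\label{potential}
U^\circ:=\sum_i\left[\frac{(u_i-N/n)^2}{2zn}+R_{zn}(u_i)\right]+\sum_j\left[\frac{(v_j-zn)^2}{2zn}+R_{zn}(v_j)\right]-R_{zn^2}(N).
\end{equation}
The quadratic part is convex. We now modify $U^\circ$ away from its typical range so as to obtain (\ref{convex}) everywhere.

Let $\delta:=L^{-5}$. Fix a smooth convex function $h_1$ that equals $t^2/2$ on $[-1,1]$ and whose second derivative has compact support. Then $h(t):=\frac{\delta^2n}zh_1(\frac t{\delta n})$ equals $t^2/(2zn)$ for $|t|\le\delta n$, and
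\[
|h'|\le C\delta,\qquad0\le h''\le\frac Cn,\qquad|h'''|\le\frac C{\delta n^2}.
\]
Let $\tilde R_m$ be the $C^1$ function on $\dR$ that equals $R_m$ for $|t-m|\le\delta m$ and is affine on either side. By Stirling's expansion, $|\tilde R_m'|\le C\delta$ and $|\tilde R_m''|\le C\delta/m$. Define $U$ on all of $\dZ_+^\cC$ by the formula (\ref{potential}), with $h(t)$ in place of $t^2/(2zn)$ and $\tilde R_m$ in place of $R_m$. From now on, $\mu$, $B_\gamma$ and $\cJ$ refer to this potential.

Call a line \emph{bad} for $\eta$ if its sum $u_i$ or $v_j$ differs from $zn$ by more than $\delta^2n$. There are at most $\delta^{-12}Z^\circ/n$ bad lines. Call $\eta$ \emph{regular} if it is feasible and $Z^\circ\le\delta^{12}n^2$. In that case $|N/n-zn|\le\delta^2n$ by Jensen's inequality, so only the brackets of bad lines contribute to $U-U^\circ$.

\begin{lemma}[Modified potential]\label{lm:potential}
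The potential $U$ satisfies (\ref{convex}). Moreover, $|U-U^\circ|\le L^CZ^\circ$ at every feasible $\eta$.
\end{lemma}

\begin{proof}
Each term of $U$ has the form $\Phi(A(\eta))$, with $A$ affine. For $\gamma=(i,j,s)$, the increment $\nabla_\gamma A$ equals $-s$ if $A$ is $u_i$, $v_j$, $v_j-zn$ or $N$. It equals $s/n-s\one_{(k=i)}$ if $A=u_k-N/n$, and it vanishes otherwise. Hence $|\nabla_\gamma U|\le CL\delta\le1/L$. Next,
\[
\nabla_\gamma\nabla_{\gamma'}\Phi(A)=\nabla_\gamma A\ \nabla_{\gamma'}A\int_{[0,1]^2}\Phi''\big(A+t\nabla_\gamma A+t'\nabla_{\gamma'}A\big)\,dt\,dt'.
\]
For $\gamma'=(i',j',s')$, put $E_{\gamma\gamma'}:=L^2\big(n^{-1}\one_{(i=i')}+n^{-1}\one_{(j=j')}+n^{-2}\big)$. Then $|\nabla_\gamma\nabla_{\gamma'}U|\le CE_{\gamma\gamma'}$. Each of the following operations changes the $(\gamma,\gamma')$ entry of the matrix in (\ref{convex}) by at most $C\delta E_{\gamma\gamma'}$: replacing $1-e^{-t}$ by $t$, discarding the terms $\tilde R_m$, and replacing the integrand by $h''(A)$ in the remaining terms. The result is a sum of matrices $h''(A)\,\nabla A\,\nabla A^{\mathsf T}$, which is positive semi-definite. The row sums of $E$ are at most $3L^3$, so the error has operator norm at most $C\delta L^3\le1/L$. This proves (\ref{convex}).

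At a feasible $\eta$, each bracket in (\ref{potential}) is $O(n)$ and the last term is $O(n^2)$, both before and after the modification. Thus $|U-U^\circ|$ is at most $Cn$ times the number of bad lines if $\eta$ is regular, and at most $Cn^2$ otherwise. Both bounds are at most $C\delta^{-12}Z^\circ$.
\end{proof}

\subsection{Building a cycle out of moves}\label{sec:compare}

\begin{lemma}[Comparison]\label{lm:compare}
We have $\cJ(\nu^\circ)\le L^C\left(\cI(\nu)+\EE_{\nu^\circ}[Z^\circ]\right)$.
\end{lemma}

\begin{proof}
Consider a term of $\cJ(\nu^\circ)$, indexed by $\eta$ and $\gamma=(i,j,s)$, and write $\eta':=\eta+\be_\gamma$. We may assume that $\eta$ is feasible, as the term vanishes otherwise. Call the pair $(\eta,\gamma)$ \emph{good} if $\eta$ is regular and neither row $i$ nor column $j$ is bad.

Suppose first that the pair is not good. Its contribution is at most $L\nu^\circ(\eta)+L\nu^\circ(\eta')$. For each feasible $\xi\in\{\eta,\eta'\}$, either $Z^\circ(\xi)\ge\delta^{12}n^2/2$, or one of $u_i(\xi),v_j(\xi)$ differs from $zn$ by at least $\delta^2n/2$. For a given $\xi$, this happens for at most $CL\delta^{-12}Z^\circ(\xi)$ values of $\gamma$. These pairs thus contribute at most $L^C\EE_{\nu^\circ}[Z^\circ]$.

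For a good pair, $\eta'$ is feasible, and the birth rate of $\pi^\circ$ is
\[
B^\circ_\gamma:=w_\gamma e^{-\nabla_\gamma U^\circ}=\frac1s\prod_{l=0}^{s-1}\frac{(u_i-l)(v_j-l)}{N-l}.
\]
Each factor of the product is $z+o(1)$, hence less than $1$. At both $\eta$ and $\eta'$, only the bad lines of $\eta$ contribute to $U-U^\circ$. Their sums do not change from $\eta$ to $\eta'$, and $N/n$ changes by at most $L/n$. Therefore
\[
\Big(\sqrt{B_\gamma}-\sqrt{B_\gamma^\circ}\Big)^2\le|B_\gamma-B^\circ_\gamma|\le2|\nabla_\gamma(U-U^\circ)|\le\frac{L^CZ^\circ}{n^2}.
\]
Let $f^\circ:=\nu^\circ/\pi^\circ$. So far we have shown that
\begin{equation}\label{reduction}
\cJ(\nu^\circ)\le L^C\EE_{\nu^\circ}[Z^\circ]+2\sum_{\text{good pairs}}\pi^\circ(\eta)B^\circ_\gamma(\eta)\Big(\sqrt{f^\circ(\eta')}-\sqrt{f^\circ(\eta)}\Big)^2.
\end{equation}

Fix a good pair and draw a uniform matching of the tokens of $\eta$. Designate $s$ tokens of row $i$ and $s$ tokens of column $j$. For $k=1,\ldots,s$ in turn, match the $k$th designated row token to the $k$th designated column token, and match their former partners to each other. After $k$ steps, the tokens outside the first $k$ designated pairs are still uniformly matched. The resulting table is
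\[
x^k=\bar\eta+k\be_{ij}+Y^k,
\]
where $\be_{ij}$ is the unit matrix at $(i,j)$ and $Y^k$ has the Fisher--Yates law with $u_i$ and $v_j$ reduced by $k$. In particular, $f^\circ(\eta)=\EE[f(x^0)]$ and $f^\circ(\eta')=\EE[f(x^s)]$. By Cauchy--Schwarz,
\[
\Big(\sqrt{f^\circ(\eta')}-\sqrt{f^\circ(\eta)}\Big)^2\le s\sum_{k=0}^{s-1}\EE\Big[\Big(\sqrt{f(x^{k+1})}-\sqrt{f(x^k)}\Big)^2\Big].
\]
Either $x^{k+1}=x^k$, or the two tables differ by a move that lowers cells $(i,j')$ and $(i',j)$, with $i'\ne i$ and $j'\ne j$. Given $Y^k=Y$, this move has probability
\[
\frac{Y_{ij'}Y_{i'j}}{(u_i-k)(v_j-k)}\le\frac{C\,Y_{ij'}Y_{i'j}}{n^2},
\]
because the tokens of a line are exchangeable. Moreover, by (\ref{picirc}),
\[
\pi^\circ(\eta)B^\circ_\gamma(\eta)\,\PP(Y^k=Y)=\frac{W(Y,\eta)}{s|\Omega|}\prod_{l=k}^{s-1}\frac{(u_i-l)(v_j-l)}{N-l}\le\frac{W(Y,\eta)}{s|\Omega|}.
\]
Now fix $i,j,i',j',s,k$ and the table $x=x^k$. The sum of $W(Y,\eta)Y_{ij'}Y_{i'j}$ over all decompositions $Y+\bar\eta=x-k\be_{ij}$ is at most $1$, since the numbers of fixed points are independent with mean at most $1$. Each move raises two cells, and $(s,k)$ takes at most $L^2$ values. By (\ref{moves}), the last sum in (\ref{reduction}) is at most $CL^2\cI(\nu)$.
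\end{proof}

We need one more observation, on conditioning. Let $\nu'$ be any law on $\Omega$ with $\nu'(\Omega_L)=1-\epsilon\ge1/2$, and set $\nu'_L:=\nu'(\cdot\,|\,\Omega_L)$. Then
\begin{equation}\label{conditioning}
D(\nu'\|\pi)\le D(\nu'_L\|\pi)+Cn^2\epsilon,\qquad\cI(\nu'_L)\le4\,\cI(\nu')+4n^2\epsilon.
\end{equation}
The first bound follows from convexity and $\log|\Omega|\le Cn^2$. For the second, write $\sqrt{(1-\epsilon)\nu'_L}=\sqrt{\nu'}-\sqrt{\nu'}\one_{\Omega\setminus\Omega_L}$, and use that the quadratic form $\frac12\sum q\,(\Delta g)^2$ is at most $n^2\sum g^2$.

\begin{proof}[Proof of Proposition \ref{pr:lsi}]
On feasible configurations, $\log(\mu/\pi^\circ)=U^\circ-U+\kappa_n$ for some number $\kappa_n$ that does not depend on $\eta$. By Lemmas \ref{lm:poisson}--\ref{lm:compare}, every $\nu$ supported on $\Omega_L$ satisfies
\begin{equation}\label{almost}
\left|D(\nu^\circ\|\pi^\circ)-\kappa_n\right|\le D(\nu^\circ\|\mu)+\EE_{\nu^\circ}|U-U^\circ|\le L^C\Big(\cI(\nu)+\frac1n\Big).
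\end{equation}
Take first $\nu=\pi_L:=\pi(\cdot\,|\,\Omega_L)$. By (\ref{piliquid}) and (\ref{conditioning}), $\cI(\pi_L)\le1/n$ and $D(\pi_L^\circ\|\pi^\circ)\le D(\pi_L\|\pi)\le1/n$. Hence $|\kappa_n|\le L^C/n$. For general $\nu$, the proposition now follows from (\ref{almost}) and Lemma \ref{lm:fixed}.
\end{proof}

\subsection{Conclusion: proof of the two theorems}

\begin{proof}[Proof of the upper bounds]
Let $\sigma(x)\ge\sigma_0$, and write $\nu_t:=P_t(x,\cdot)$ and $H(t):=D(\nu_t\|\pi)\le Cn^2$. The inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ gives $H'(t)\le-4\,\cI(\nu_t)$. By Proposition \ref{pr:melting}, $\nu_t(\Omega\setminus\Omega_L)\le n^{-3}$ for all $t\in[t_0,n^2]$, where $t_0:=C\|x\|_\infty=O(n)$. On this interval, Proposition \ref{pr:lsi} and (\ref{conditioning}) yield $H(t)\le L^{C}(\cI(\nu_t)+1/n)$. Integrating, we find
\[
H(t_0+s)\le H(0)\,e^{-s/L^{C}}+\frac{L^{C}}n\qquad(0\le s\le n^2-t_0).
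\]
For $s=L^{C+1}$, the right-hand side tends to zero uniformly in $x$. By Pinsker's inequality, this proves the upper bound in Theorem \ref{th:fast}.

From an arbitrary table, apply this estimate at the stopping time $\tau$ of Proposition \ref{pr:growth}. We have $\|X(\tau)\|_\infty\le r=O(n)$, and the distance to equilibrium is non-increasing in time. The strong Markov property then gives the upper bound in Theorem \ref{th:main}.
\end{proof}

\begin{proof}[Proof of the lower bounds]
For Theorem \ref{th:fast}, let $t:=\frac12\|x\|_\infty-L$, which we may assume to be positive. By (\ref{rates}), the number of particles lost by a largest cell before time $t$ is dominated by a Poisson variable of mean $t$. Chebyshev's inequality gives $P_t(x,\Omega_L)\le1/L$, whereas $\pi(\Omega_L)\to1$ by (\ref{piliquid}).

For Theorem \ref{th:main}, start from the diagonal table, and let $\Phi(x):=n+\sum_{i\ne j}x_{ij}$. Then $S\le\Phi$, and (\ref{rates}) gives
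\[
\cL\Phi\le\sum_iq^-_{ii}\le n\sigma\le\frac\Phi n.
\]
Hence $\EE[\Phi(X(t))]\le ne^{t/n}$. Let $\Omega_\star$ be the set of tables with trace larger than $rn/2$. At time $t=n\log n-An$, Markov's inequality gives $\PP(X(t)\notin\Omega_\star)\le2e^{-A}n/r$. Under $\pi$, the trace has mean $r$ by symmetry, so $\pi(\Omega_\star)\le2/n$. The distance to equilibrium at time $t$ is therefore at least $1-2e^{-A}/\rho-o(1)$, which exceeds $\varepsilon$ when the constant $A$ is large enough.
\end{proof}

\end{document}
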